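\documentclass[11pt]{amsart}
\usepackage[left=1in, right=1in, top=1.2in, bottom=1.2in]{geometry}
\usepackage{amssymb, mathtools, enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fii}{\mathfrak i}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\LL}{\mathrm L}
\newcommand{\ab}{\mathrm{ab}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Frac}{Frac}

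\begin{document}

\title{A division ring without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every countable field $k$ of characteristic zero we construct a noncommutative division ring with centre $k$ whose multiplicative group has no free subsemigroup of rank two, and hence no free non-cyclic subgroup. This disproves conjectures of Lichtman, Makar-Limanov and Klein. Combined with a theorem of Chiba, it shows that Lichtman's conjecture holds for all division rings with a given centre of characteristic zero exactly when that centre is uncountable.
\end{abstract}

\subjclass[2020]{16K40, 12E15, 20E05, 17B70, 17B63}
\keywords{Division rings, free groups, free semigroups, inert elements, Poisson fields}

\maketitle

\section{Introduction}

In 1977 Lichtman \cite{Li1} conjectured that the multiplicative group $D^*$ of a noncommutative division ring $D$ always has a free subgroup of rank two. Makar-Limanov \cite{ML} made the weaker conjecture that $D^*$ has a free subsemigroup of rank two, and Klein \cite{Kl} extended this to noncommutative domains; see \cite{Le} for an account. Lichtman's conjecture is a theorem when $D$ is finite-dimensional over its centre \cite{Li2, Gon} and when the centre is uncountable \cite{Chi}. Bell and Gon\c calves \cite{BG} proved it for the quotient division ring $K(x;\sigma,\delta)$ of every Ore extension of a field. More recently Chua and Hai \cite[Theorem 2.3]{CH}, who record the general case as open, obtained free subgroups whenever $D^*$ has a non-abelian locally generalized radical subgroup, for instance a non-abelian solvable one. The Kurosh problem for division rings was recently answered in the negative \cite{OAI}. That theorem concerns algebraicity over the centre, and we use neither it nor its method.

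The division rings treated in \cite{BG} carry a discrete valuation with commutative residue field, and in the automorphism case the free subgroups are found among the elements congruent to $1$. We show that the conjecture fails, and that it already fails for division rings with such a valuation.

\begin{theorem}\label{thm:main}
Let $k$ be a countable field of characteristic zero. There is a countable noncommutative division ring $D$ with centre $k$ such that any two elements $u,v\in D$ satisfy a relation
$$W(u,v)=W'(u,v),$$
where $W,W'$ are distinct elements, depending on $u$ and $v$, of the free semigroup of rank two. In particular $D^*$ has no free non-cyclic subgroup. Moreover, $D$ has a discrete valuation whose associated graded ring is commutative.
\end{theorem}

Thus all three conjectures are false. The countability hypothesis cannot be removed.

\begin{corollary}\label{cor:centre}
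For a field $k$ of characteristic zero the following are equivalent:
\begin{enumerate}
\item every noncommutative division ring with centre $k$ has a free multiplicative subgroup of rank two;
\item every such division ring has a free multiplicative subsemigroup of rank two;
\item $k$ is uncountable.
\end{enumerate}
\end{corollary}

Our argument needs characteristic zero, and it leaves the conjectures open in positive characteristic.

We start from a deformation of the Poisson field of a free Lie algebra, in the spirit of Cohn's embedding of enveloping algebras in division rings \cite{Co}. We then list the pairs of elements and impose one long relation for each pair, a scheme familiar from the work of Golod \cite{Gol} and Ol'shanskii \cite{Ol}. The difficulty is to keep the ring from collapsing. Each relation has a symbol in a graded Lie algebra, and we show that there is no collapse if these symbols are \emph{inert} in the sense of Anick \cite{An} and Halperin and Lemaire \cite{HL}. What is needed, then, is a class of graded Lie algebras in which an inert relation can be imposed on any prescribed pair of elements without leaving the class. Theorem \ref{thm:lie} provides such a class.

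In \S\ref{sec:pre} we collect facts on graded Lie algebras and state Theorem \ref{thm:lie}. Its proof occupies \S\ref{sec:nil} and \S\ref{sec:lie}. In \S\ref{sec:div} we pass from inert relations to division rings. Theorem \ref{thm:main} is proved in \S\ref{sec:main}, and \S\ref{sec:app} contains the proof of Corollary \ref{cor:centre} and an application to groups.

\section{Preliminaries}\label{sec:pre}

In \S\S\ref{sec:pre}--\ref{sec:lie} we work over a countable field $F$ of characteristic zero. \emph{Graded} means graded by $\mathbb N^r$ for some $r\geq1$, and \emph{homogeneous} refers to the whole grading. The first coordinate is called the \emph{degree}. A graded space $X$ is assumed to be finite-dimensional in each degree, and $h_X(t)$ is its Hilbert series with respect to degree. All Lie algebras, ideals and modules are graded, and Lie algebras are concentrated in positive degrees.

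We write $\LL(H)\subseteq T(H)$ for the free Lie algebra and the tensor algebra on $H$. The elements of $H^{\otimes j}$ are said to have \emph{length} $j$. By the Shirshov--Witt theorem a subalgebra $\fn$ of $\LL(H)$ is free. Any homogeneous lift of a basis of $\fn^{\ab}=\fn/[\fn,\fn]$ generates it freely, so $h_{U(\fn)}^{-1}=1-h_{\fn^{\ab}}$. The Poincar\'e--Birkhoff--Witt (PBW) order is additive on products. Hence
\begin{equation}\label{eq:atom}
\text{a nonzero element of $\LL(H)$ is not a product of two elements of positive length.}
\end{equation}

Suppose that $H$ is a module over a Lie algebra $\fq$, and that $\fm\subseteq \LL(H)$ is an ideal of $\fq\ltimes \LL(H)$. Put $\fk=\LL(H)/\fm$. For a $\fq$-module $X$ we regard $U(\fk)\otimes X$ as the induced $\fq\ltimes\fk$-module. The composite
$$\partial\colon \LL(H)\subseteq T(H)\otimes H\longrightarrow U(\fk)\otimes H$$
is $\fq$-linear and satisfies $\partial[a,b]=a\,\partial b-b\,\partial a$. Since $\fm^{\ab}={\rm Tor}_1^{T(H)}(U(\fk),F)$, it induces an injection of $\fq\ltimes\fk$-modules, the Magnus embedding
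\begin{equation}\label{eq:magnus}
\fm^{\ab}\hookrightarrow U(\fk)\otimes H .
\end{equation}

For an ideal $\fn$ of a Lie algebra $\fg$, with lower central series $\gamma_j\fn$, put
$$\gr\fn=\bigoplus_{j\ge1}\gamma_j\fn/\gamma_{j+1}\fn,\qquad \gr_\fn\fg=(\fg/\fn)\ltimes\gr\fn,$$
and add $j$ to the list of gradings. If $\fn$ is free then $\gr\fn=\LL(\fn^{\ab})$.

\begin{definition}
A homogeneous element $\rho\in\fg$ of degree $n$ is \emph{inert} if
$h_{U(\fg/(\rho))}^{-1}=h_{U(\fg)}^{-1}+t^n$.
\end{definition}

An inert element is nonzero, and inertness is unaffected by extension of scalars.

\begin{lemma}\label{lem:inert}
Let $\rho\in\fn$ be homogeneous, and suppose that its leading form $\omega$ is inert in $\gr_\fn\fg$. Then $\rho$ is inert in $\fg$, and $\gr_{\fn/(\rho)}(\fg/(\rho))=(\gr_\fn\fg)/(\omega)$.
\end{lemma}

\begin{proof}
Let $B,B',B''$ be the enveloping algebras of $\fg$, $\fg/(\rho)$ and $(\gr_\fn\fg)/(\omega)$, and let $n=\deg\rho$. If $C$ is a graded complement of $B\rho B$ in $B$, then induction on degree gives $B\rho B=C\rho B$. Also $(\gr_\fn\fg)/(\omega)$ maps onto $\gr_{\fn/(\rho)}(\fg/(\rho))$. Hence, coefficientwise,
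$$h_B\le h_{B'}(1+t^nh_B)\le h_{B''}(1+t^nh_B)=h_B .$$
Both inequalities are therefore equalities, and these are the two assertions.
\end{proof}

A $\fq$-module is \emph{torsion-free} if every nonzero element of $U(\fq)$ acts injectively on it. We need a weaker property.

\begin{definition}
A $\fq$-module $H$ is \emph{ample} if $H^{\otimes m}$ is torsion-free for some $m\geq1$.
\end{definition}

\begin{lemma}\label{lem:ample}
\begin{enumerate}[{\rm(a)}]
\item If $X$ is torsion-free (respectively ample), then so is $X\otimes X'$ for every module $X'$.
\item Submodules and extensions of ample modules are ample. Nonzero elements of $\fq$ act injectively on an ample module.
\item Let $\fq'=\fq\ltimes\fk$ have a grading, called length, which is zero on $\fq$ and positive on $\fk$. Let $X$ be a $\fq'$-submodule of an induced module $U(\fk)\otimes X_0$. If $X$ is ample over $\fq$, then it is ample over $\fq'$.
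\end{enumerate}
\end{lemma}

\begin{proof}
(a) Filtering $X'$ by degree, we get a separated filtration of $X\otimes X'$ whose factors are sums of copies of $X$. This proves the torsion-free case, and the ample case follows from it.

(b) The claim on submodules is clear. Let $X$ be an extension of $X_1$ by $X_2$, with $X_i^{\otimes m_i}$ torsion-free. Then $X^{\otimes(m_1+m_2)}$ is filtered by tensor products having $X_1^{\otimes m_1}$ or $X_2^{\otimes m_2}$ as a factor, and (a) applies. Finally, if $a\in\fq$ kills $z$ then it kills $z^{\otimes m}$.

(c) We first show that $U(\fk)\otimes Y$ is torsion-free over $\fq'$ when $Y$ is torsion-free over $\fq$. Take nonzero elements $\sum f_iu_i\in U(\fk)U(\fq)$ and $\sum g_j\otimes y_j$. Here the $f_i$ are distinct PBW monomials, as are the $g_j$, and the $u_i$ and $y_j$ are nonzero. The action of $\fq$ raises degree on $U(\fk)$. So the component of the product of least possible degree in the first factor is $\sum f_ig_j\otimes u_iy_j$, summed over the $f_i$ and $g_j$ of least degree. In a monomial order refining PBW order, its leading coefficient is a single $u_iy_j$, which is nonzero.

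Now let $X^{\otimes m}$ be torsion-free over $\fq$, and filter it by length. Each factor $Y$ is killed by $\fk$ and is torsion-free over $\fq$. Then $X\otimes Y$ embeds in the induced module $U(\fk)\otimes(X_0\otimes Y)$, which is torsion-free by (a) and the previous paragraph. Hence $X^{\otimes(m+1)}$ is torsion-free over $\fq'$.
\end{proof}

\begin{definition}\label{def:depth}
Let $\fii$ be an ideal of $\fg$. The pair $(\fg,\fii)$ has \emph{depth} $0$ if it is $(\fq\ltimes \LL(H),\LL(H))$ for an ample $\fq$-module $H$, and length is one of its gradings. It has \emph{depth} $d+1$ if $\fg$ has an ideal $\fn\subseteq\fii$ such that:
\begin{enumerate}
\item[(D1)] every homogeneous element of $\fii/\fn$ is ad-nilpotent on $\fii/\fn$;
\item[(D2)] if $a\in\fg$ and $b\in\fii$ are homogeneous and linearly independent modulo $\fn$, then $[a,b]\notin[\fn,\fn]$;
\item[(D3)] the pair $(\gr_\fn\fg,\gr\fn)$ has depth $d$.
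\end{enumerate}
\end{definition}

No condition is placed on $\fq$. The following result is the core of the construction.

\begin{theorem}\label{thm:lie}
Let $(\fg,\fii)$ have finite depth.
\begin{enumerate}[{\rm(a)}]
\item If $a\in\fg$ and $b\in\fii$ are homogeneous and linearly independent, then $[a,b]\neq0$.
\item Let $a,b\in\fii$ be nonzero homogeneous elements of different degrees. Then there are Lie polynomials $w$ in two variables, with integer coefficients, homogeneous in each variable and of arbitrarily large degree, such that $\rho=w(a,b)$ is inert in $\fg$ and $(\fg/(\rho),\fii/(\rho))$ has finite depth.
\end{enumerate}
\end{theorem}

\section{Nil quotients of free Lie algebras}\label{sec:nil}

In this section we construct ideals satisfying (D1) for which the images under $\partial$ of prescribed elements stay independent. We begin by choosing the positions in a word at which relations will be imposed.

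\begin{lemma}\label{lem:windows}
Let $\delta,\ell_1,\ell_2,\ldots$ be positive integers. There are multiples $d_i\geq\delta$ of $\ell_i$ and sets $G_i\subseteq\mathbb N$ with the following properties. For $g\in G_i$ call $[g,g+2d_i]$ a \emph{window} of type $i$, with \emph{marked points} $g$, $g+d_i$, $g+2d_i$.
\begin{enumerate}[{\rm(a)}]
\item For each $i$ there is $\nu_i$ such that $G_i$ meets $\{n,n+\ell_i,\ldots,n+\nu_i\ell_i\}$ for every $n\in\mathbb N$.
\item Of any two windows, one has all its marked points at distance more than $\delta$ from the whole of the other.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an irrational $\theta$. We choose nonempty open arcs $I_1\supseteq I_2\supseteq\cdots$ of $\mathbb R/\mathbb Z$, the first arbitrarily. Given $I_i$, take a multiple $d_i\ge\delta$ of $\ell_i$ with $d_i\theta$ so near $0$ that $\xi,\xi+d_i\theta,\xi+2d_i\theta\in I_i$ for some $\xi$. Take a small open arc $J$ about $\xi$. We may assume that $J$, $J+d_i\theta$ and $J+2d_i\theta$ lie in $I_i$, and that the arcs $J+j\theta$ with $-\delta\le j\le 2d_i+\delta$ are pairwise disjoint and miss some open arc $I_{i+1}\subseteq I_i$. Put $G_i=\{g\in\mathbb N: g\theta\in J\}$.

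Finitely many of the arcs $J-j\ell_i\theta$ with $j\geq0$ cover the circle, which gives (a). Two elements of $G_i$ differ by more than $2d_i+2\delta$. A marked point $n$ of a window of type greater than $i$ has $n\theta\in I_{i+1}$, so it is not within $\delta$ of a window of type $i$. This gives (b).
\end{proof}

\begin{proposition}\label{prop:nil}
Let $H$ be a $\fq$-module with $H^{\otimes\delta}$ torsion-free, and let $V$ be a $\fq$-submodule of the length $\delta$ part of $\LL(H)$. Then $\fq\ltimes \LL(H)$ has an ideal $\fm\subseteq \LL(H)$, graded also by length, such that, with $\fk=\LL(H)/\fm$:
\begin{enumerate}[{\rm(a)}]
\item every homogeneous element of $\fk$ is ad-nilpotent on $\fk$, and $\fm\cap V=0$;
\item the map $U(\fk)\otimes V\to U(\fk)\otimes H$, $z\otimes v\mapsto z\,\partial v$, is injective.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $R=U(\fq)$, $T=T(H)$ and $T_j=H^{\otimes j}$. List the nonzero homogeneous elements of $\LL(H)$ as $c_1,c_2,\ldots$, and apply Lemma \ref{lem:windows} to their lengths $\ell_1,\ell_2,\ldots$. To a window $[g,e]$ of type $i$ attach the submodule $Z_{g,e}=R\cdot c_i^{2d_i/\ell_i}$ of $T_{e-g}$. For $0\le j\le j'$ define
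$$P[j,j']=T_{j'-j}\Big/\sum_{[g,e]\subseteq[j,j']}T_{g-j}\,Z_{g,e}\,T_{j'-e},$$
the sum being over windows. If no window contained in $[j,j']$ has $l\in[j,j']$ in its interior, then $P[j,j']=P[j,l]\otimes P[l,j']$.

The space $P=\bigoplus_nP[0,n]$ is the quotient of $T$ by a proper graded $\fq$-stable right ideal. Let $\fm=\{c\in \LL(H): Pc=0\}$. This is an ideal of $\fq\ltimes \LL(H)$. By Lemma \ref{lem:windows}(a), some power $c_i^\nu$ kills $P$, and then $\ad(c_i)^{2\nu}\LL(H)\subseteq\fm$. Every window has length at least $2\delta$, so $P[0,\delta]=T_\delta$ and $\fm\cap V=0$. This proves (a).

For a right $U(\fk)$-module $X$, let $\Phi_X\colon X\otimes V\to X\otimes H$ be given by $z\otimes v\mapsto z\,\partial v$. We claim that $\Phi_P$ is injective. In length $n$ it is the composite
$$P[0,n-\delta]\otimes V\subseteq P[0,n-\delta]\otimes T_\delta\longrightarrow P[0,n-1]\otimes H .$$
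The kernel $\mathcal K$ of the second map comes from the windows $[g,e]$ with $n-\delta<e<n$. By Lemma \ref{lem:windows}(b) there is at most one of these, and we may assume that there is one. Let $i$ be its type and $g'$ its midpoint. Every other window contained in $[0,e]$ is at distance more than $\delta$ from $g$, $g'$ and $e$. Therefore
$$P[0,n-\delta]\otimes T_\delta=P[0,g]\otimes X_1\otimes X_2\otimes T_{n-e},$$
where $X_1=P[g,g']$ and $X_2=P[g',n-\delta]\otimes T_{e-n+\delta}$. In these terms
$$\mathcal K=P[0,g]\otimes R(w_1\otimes w_2)\otimes T_{n-e},$$
where $w_1\in X_1$ and $w_2\in X_2$ are the images of $c_i^{d_i/\ell_i}$. We may assume that both are nonzero. Since $X_1=T_\delta\otimes P[g+\delta,g']$ is torsion-free, $Rw_1$ is free.

Suppose that $0\neq\zeta\in\mathcal K$ lies in $P[0,n-\delta]\otimes V$. Let $q^\alpha$ run through a PBW basis of $R$. Up to the order of the tensor factors,
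$$\zeta=\sum_\alpha q^\alpha(w_1\otimes w_2)\otimes z_\alpha,\qquad z_\alpha\in P[0,g]\otimes T_{n-e}.$$
Choose $\alpha$ with $z_\alpha\ne0$ and $|\alpha|$ maximal. Apply to the factor $X_1$ a linear functional which is $1$ on $q^\alpha w_1$ and $0$ on every other $q^\beta w_1$. Since
$$q^\beta(w_1\otimes w_2)=\sum_{\gamma\le\beta}\binom\beta\gamma q^\gamma w_1\otimes q^{\beta-\gamma}w_2,$$
the result is $w_2\otimes z_\alpha$. It lies in $P[0,g]\otimes P[g',n-\delta]\otimes V$. Applying suitable functionals to $P[0,g]$ and $P[g',n-\delta]$, we obtain a nonzero element of $V$ which is the product of an element of $T_{e-n+\delta}$ and an element of $T_{n-e}$. This contradicts \eqref{eq:atom} and proves the claim.

Finally let $X=P\otimes U(\fk)$, with the diagonal right action of $\fk$. Filtering the second factor by degree gives a separated filtration of $X$ whose factors are sums of copies of $P$. So $\Phi_X$ is injective. On the other hand, over a Hopf algebra the tensor product of any module with a free module is free. Thus $X$ is a nonzero free $U(\fk)$-module, and (b) follows.
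\end{proof}

\section{Proof of Theorem \ref{thm:lie}}\label{sec:lie}

We first verify (D2) in the situation of \S\ref{sec:nil}, and then study one quadratic relation.

\begin{lemma}\label{lem:D2}
If $(\fg,\fii)=(\fq\ltimes \LL(H),\LL(H))$ has depth $0$, then every ideal $\fm\subseteq\fii$ of $\fg$ satisfies {\rm(D2)}.
\end{lemma}

\begin{proof}
Let $a,b$ be as in (D2), and suppose that $[a,b]\in[\fm,\fm]$. Then $\partial[a,b]=0$ in $U(\fk)\otimes H$, where $\fk=\fii/\fm$. We have $\partial b\neq0$, since multiplication sends it to the image of $b$ in $U(\fk)$. If $a\in\fq$ then $a\,\partial b=0$, contrary to Lemma \ref{lem:ample}(a),(b).

Otherwise $a\in\fii$, and $a,b$ span a two-dimensional abelian subalgebra of $\fk$. So $U(\fk)\otimes H$ is a free module over the polynomial ring $F[a,b]$. Now $a\,\partial b=b\,\partial a$ forces $\partial b=bz$ with $z$ of degree $0$. But $U(\fk)\otimes H$ is zero in degree $0$.
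\end{proof}

\begin{lemma}\label{lem:quad}
Let $(\fg,\fii)=(\fq\ltimes \LL(N),\LL(N))$ have depth $0$. Let $v_1,\ldots,v_4$ lie in one homogeneous component of $N$ and form a basis of a free $U(\fq)$-submodule $V$. Then $\omega=[v_1,v_2]+[v_3,v_4]$ is inert in $\fg$, and $(\fg/(\omega),\fii/(\omega))$ has depth $1$.
\end{lemma}

\begin{proof}
Put $\fn=[\fii,\fii]$, $\fq'=\fg/\fn=\fq\ltimes N$, $R=U(\fq)$ and $R'=U(\fq')$. By \eqref{eq:magnus}, $\fn^{\ab}$ embeds in $\Sym(N)\otimes N$. The image of $\omega$ lies in the submodule $\Sym(N)\otimes V=(R')^4$, where it is the row
$$\mathbf v=(-v_2,v_1,-v_4,v_3).$$
Hence $R'\omega\subseteq\fn^{\ab}$ is free of rank one. Put $H=\fn^{\ab}/R'\omega$.

Let $u$ run through homogeneous lifts to $U(\fg)$ of a basis of $R'$. The elements $\ad(u)\omega$ generate $(\omega)$ as an ideal of $\fn$. They are linearly independent in $\fn^{\ab}$, so they are part of a free generating set of $\fn$. Thus $\fn/(\omega)$ is free, with abelianization $H$. With $n=\deg\omega$ we get
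$$h_{U(\fg/(\omega))}^{-1}=h_{R'}^{-1}(1-h_H)=h_{R'}^{-1}(1-h_{\fn^{\ab}}+t^nh_{R'})=h_{U(\fg)}^{-1}+t^n,$$
so $\omega$ is inert.

We check Definition \ref{def:depth} for the ideal $\fn/(\omega)$. Condition (D1) holds because $\fii/\fn$ is abelian. In (D2) we have $b\in N$, while $a$ lies in $\fq$ or in $N$. As $[\fn,\fn]$ starts in length $4$, it suffices to show that $[a,b]\notin(\omega)$. For $a\in\fq$ this follows from Lemma \ref{lem:ample}(b). For $a\in N$, note that the length $2$ part of $(\omega)$ is $R\omega\subseteq\bigwedge^2N$. If $0\ne u\in R$, then $u(v_1\wedge v_2)$ and $u(v_3\wedge v_4)$ are nonzero, because $V\otimes V$ is torsion-free. They are supported on the independent subspaces $Rv_1+Rv_2$ and $Rv_3+Rv_4$. So $u\omega$ has rank at least $4$ and is not $a\wedge b$.

For (D3) we must show that $H$ is ample over $\fq'$. Consider the natural map
$$H\subseteq(\Sym(N)\otimes N)/R'\mathbf v\longrightarrow \Sym(N)\otimes (N/V).$$
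Its image lies in $\bigoplus_{j\ge1}\Sym^j(N)\otimes (N/V)$. In characteristic zero this embeds as a $\fq$-module in $N\otimes\Sym(N)\otimes (N/V)$. The image is therefore ample over $\fq$, and hence over $\fq'$ by Lemma \ref{lem:ample}(c).

The kernel embeds in $(R')^4/R'\mathbf v$, which we claim is torsion-free. If not, we have $uz=u'\mathbf v$ with $u\neq0$ and $z\notin R'\mathbf v$, and we choose $z$ of least PBW order. Taking leading terms in the polynomial ring $\gr R'$ gives $\bar u\bar z=\bar u'\,\mathbf v$. The entries of $\mathbf v$ are coprime there, so $\bar z$ is a multiple of $\mathbf v$. Subtracting an element of $R'\mathbf v$ from $z$ then lowers its order, a contradiction. By Lemma \ref{lem:ample}(b), $H$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lie}]
Both parts are proved by induction on the depth.

(a) In depth $0$, either $a\in \LL(H)$, and we use that an abelian subalgebra of a free Lie algebra has dimension at most one, or $a\in\fq$, and we use Lemma \ref{lem:ample}(a),(b). In positive depth, let $\fn$ be as in Definition \ref{def:depth} and suppose that $[a,b]=0$. By (D2) the span of $a$ and $b$ meets $\fn$ nontrivially. So this span has a homogeneous basis with one member in $\fn$ and with linearly independent leading forms in $\gr_\fn\fg$. These forms commute, contrary to the induction hypothesis.

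(b) Suppose first that the depth is positive. By (D1), for some $\nu$ the elements $a'=\ad(a)^\nu b$ and $b'=[a,a']$ lie in $\fn$. They have different degrees and are nonzero by (a). Apply the induction hypothesis to their leading forms, obtaining a Lie polynomial $w'$ of large degree, and put $\rho=w'(a',b')\in[\fn,\fn]$. By Lemma \ref{lem:inert}, $\rho$ is inert and $\fn/(\rho)$ satisfies (D3). Conditions (D1) and (D2) persist because $(\rho)\subseteq[\fn,\fn]$.

Now let $(\fg,\fii)=(\fq\ltimes \LL(H),\LL(H))$ have depth $0$, and put $R=U(\fq)$. The elements $a,b$ freely generate a free Lie algebra. Choose linearly independent Lie monomials $a',b'$ in $a,b$ of the same large bidegree, so that $Y=Ra'+Rb'$ is torsion-free. Then choose five linearly independent Lie monomials $s_0,\ldots,s_4$ in $a',b'$ of the same bidegree, and let $l$ be their total degree in $a',b'$.

We claim that the $s_j$ are a basis of a free $R$-submodule $V$ of $Y^{\otimes l}$. Since $a'$ and $b'$ have equal degree, they form a basis of the trivial module $\bar Y=Y/\fq Y$. Write $s_j=a's_j'+b's_j''$ in the free algebra on $a',b'$. By \eqref{eq:atom} the $s'_j$ are linearly independent. Map $Y^{\otimes l}$ to $Y\otimes\bar Y^{\otimes(l-1)}$, and project the second factor onto the bidegree of the $s_j'$. This map is $R$-linear and sends $s_j$ to $a'\otimes s_j'$, which proves the claim.

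Apply Proposition \ref{prop:nil} to $V$. Put $\fq'=\fg/\fm=\fq\ltimes\fk$ and $N=\fm^{\ab}$. By \eqref{eq:magnus} and Lemma \ref{lem:ample}, $N$ is ample over $\fq'$. Hence $(\gr_\fm\fg,\gr\fm)=(\fq'\ltimes \LL(N),\LL(N))$ has depth $0$.

By Proposition \ref{prop:nil}(b), the elements $\partial s_0,\ldots,\partial s_4$ are independent over $U(\fq')$. Choose $\nu$ so that $v_j=\ad(s_0)^\nu s_j$ lies in $\fm$ for $1\le j\le4$. Then
$$\partial v_j\in s_0^\nu\,\partial s_j+U(\fk)\,\partial s_0,$$
and $s_0\neq0$ in the domain $U(\fq')$. So the images of $v_1,\ldots,v_4$ in $N$ are a basis of a free submodule. Put
$$\rho=[v_1,v_2]+[v_3,v_4]\in[\fm,\fm].$$
This has the required form $w(a,b)$. By Lemmas \ref{lem:quad} and \ref{lem:inert}, $\rho$ is inert and $\fm/(\rho)$ satisfies (D3) with $d=1$. This ideal satisfies (D1) by Proposition \ref{prop:nil}(a) and (D2) by Lemma \ref{lem:D2}. Thus the quotient pair has depth $2$.
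\end{proof}

\section{From inert relations to division rings}\label{sec:div}

Let $k$ be a countable field of characteristic zero. Let $\ff=\bigoplus_{m\geq1}\ff_m$ be the free Lie $k$-algebra on two generators $x,y$ of degree $1$. Fix a homogeneous basis of $\ff$, whose members will be denoted $e,e'$. Put
$$S=\Sym(\ff),\qquad S_m=\Sym(\ff_1\oplus\cdots\oplus\ff_m),\qquad Q=\Frac(S).$$
The bracket of $\ff$ extends to the Poisson bracket
\begin{equation}\label{eq:poisson}
\{g,g'\}=\sum_{e,e'}\frac{\partial g}{\partial e}\,\frac{\partial g'}{\partial e'}\,[e,e']
\end{equation}
on $Q$.

We use Gutt's star product \cite{Gu}. Symmetrization identifies $S[\hbar]$ with the $k[\hbar]$-algebra generated by $\ff$ subject to $ee'-e'e=\hbar[e,e']$. By the Campbell--Hausdorff formula, the resulting product is
$$g*g'=gg'+\tfrac\hbar2\{g,g'\}+\sum_{j\geq2}\hbar^jC_j(g,g'),$$
where $C_j$ is a bidifferential operator with polynomial coefficients which lowers polynomial degree by $j$. Associativity is an identity of differential operators. So the same formula makes $Q[[\hbar]]$ a ring, with subrings $S[1/f][[\hbar]]$ for $0\ne f\in S$. From now on series are multiplied by this product, and we omit the star.

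For a series $z$ let $z_0$ be its constant term. Put $\langle z,z'\rangle=\hbar^{-1}(zz'-z'z)$, so that $\langle z,z'\rangle_0=\{z_0,z_0'\}$. Let $\tau$ be the automorphism of $Q[[\hbar]]$ which doubles $\hbar$ and every $e$. We call $z$ \emph{pure} of weight $d\in\mathbb Z$ if $\tau(z)=2^dz$. Purity is needed only to make the centre equal to $k$.

Let $\mathcal A$ be the smallest subring of $Q[[\hbar]]$ which contains the set $Q\cup\{\hbar\}$ and is closed under inverting units and dividing multiples of $\hbar$ by $\hbar$. It is countable, and each of its elements lies in some $S[1/f][[\hbar]]$. To a prime ideal $\fp$ of $S$ we attach the rings
$$A=\bigcup_{f\notin\fp}\mathcal A\cap S[1/f][[\hbar]],\qquad O=S_\fp=A/\hbar A,\qquad O_m=(S_m)_{\fp\cap S_m}.$$
An element of $A$ is a unit exactly when its constant term is a unit of $O$. Let $K$ and $K_m$ be the residue fields of $O$ and $O_m$. For $g\in O_m$ define the \emph{symbol}
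$$\sigma_m(g)=\sum_{\deg e=m}\overline{\partial g/\partial e}\otimes e\in K\otimes\ff_m,$$
where bars denote residues. If $g\in O_m$ and $g'\in O_{m'}$ with $m,m'\ge1$, then \eqref{eq:poisson} shows that
\begin{equation}\label{eq:symbol}
\{g,g'\}\in O_{m+m'-1}+O_{m+m'-1}\ff_{m+m'},\qquad \sigma_{m+m'}(\{g,g'\})=[\sigma_m(g),\sigma_{m'}(g')] .
\end{equation}
For a word $\mathbf w=e_1\cdots e_l$ in $x,y$ we write $\mathbf w\cdot r=\langle e_1,\langle e_2,\ldots\langle e_l,r\rangle\ldots\rangle\rangle$.

\begin{definition}\label{def:pres}
A \emph{presentation} consists of a prime $\fp$, a finite or infinite sequence $r_1,r_2,\ldots$ of pure elements of $A$, and integers $2<n_1<n_2<\cdots$, subject to three conditions.
\begin{enumerate}
\item[(P1)] For some $f_i\in S_{n_i-1}\setminus\fp$ we have $r_i\in S[1/f_i][[\hbar]]$. Moreover $(r_i)_0\in O_{n_i-1}+O_{n_i-1}\ff_{n_i}$.
\item[(P2)] The symbol $\rho_i=\sigma_{n_i}((r_i)_0)$ is inert in $(K\otimes\ff)/(\rho_1,\ldots,\rho_{i-1})$.
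\end{enumerate}
Let $\fr$ be the ideal generated by all the $\rho_i$, and put $\fg=(K\otimes\ff)/\fr$. We give $\mathbf w\cdot r_i$ the \emph{level} $m=n_i+|\mathbf w|$. By \eqref{eq:symbol}, its constant term lies in $O_{m-1}+O_{m-1}\ff_m$ and has symbol $\ad(\mathbf w)\rho_i$.
\begin{enumerate}
\item[(P3)] There are sets $\mathcal B_m$ of elements $\mathbf w\cdot r_i$ of level $m$, whose symbols form a basis of $\fr_m$, such that for each $m$ the constant terms of $\mathcal B_1\cup\cdots\cup\mathcal B_m$ generate the maximal ideal of $O_m$.
\end{enumerate}
\end{definition}

Fix a presentation. The constant terms of $\mathcal B_m$ define affine-linear polynomials in $K_{m-1}\otimes\Sym(\ff_m)$ with independent linear parts. So (P3) says that
\begin{equation}\label{eq:prime}
\fp\cap S_m=\ker\Bigl(S_m\to \bigl(K_{m-1}\otimes\Sym(\ff_m)\bigr)/(b_0: b\in\mathcal B_m)\Bigr)
\end{equation}
for all $m$. This has three consequences.
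\begin{itemize}
\item The extension $K_m/K_{m-1}$ is purely transcendental of degree $\dim\fg_m$.
\item The generators in (P3) are a regular system of parameters of $O_m$, and hence a regular sequence.
\item By induction on $m$, the prime $\fp$ is $\tau$-stable, that is, homogeneous for polynomial degree.
\end{itemize}

The next lemma is the Lie algebra form of the fact that all identities among the relators of an aspherical presentation are Peiffer identities.

\begin{lemma}\label{lem:peiffer}
Let $\mathcal T$ be the free left $U(K\otimes\ff)$-module on symbols $\epsilon_i$ of degree $n_i$, and define $\phi\colon\mathcal T\to\fr$ by $u\epsilon_i\mapsto\ad(u)\rho_i$. Then $\ker\phi$ is spanned by the elements $\phi(\xi)\eta+\phi(\eta)\xi$ with $\xi,\eta\in\mathcal T$.
\end{lemma}

\begin{proof}
These elements span a submodule $Z\subseteq\ker\phi$. The rule $[\xi,\eta]=\phi(\xi)\eta$ makes $\mathcal T/Z$ a graded Lie algebra mapping onto $\fr$. Its abelianization is $\mathcal T/\fr\mathcal T=\bigoplus_i U(\fg)\epsilon_i$. By (P2) we have $h_{U(\fg)}^{-1}=1-2t+\sum_i t^{n_i}$. Hence
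$$h_{\fr^{\ab}}=1-h_{U(\fr)}^{-1}=1-(1-2t)h_{U(\fg)}=h_{U(\fg)}\sum_it^{n_i}.$$
So $\mathcal T/Z\to\fr$ is bijective on abelianizations. As $\fr$ is free, this map has a graded section. The section is onto modulo brackets, and therefore onto.
\end{proof}

Let $M$ be the smallest two-sided ideal of $A$ which contains every $r_i$ and satisfies $\langle A,M\rangle\subseteq M$. It is $\tau$-stable.

\begin{proposition}\label{prop:flat}
We have $M\cap\hbar A=\hbar M$ and $A/(M+\hbar A)=K$.
\end{proposition}

\begin{proof}
The quotient $\bar M=M/\hbar M$ is an $O$-module, and $\langle\ ,\ \rangle$ induces a bracket $O\times\bar M\to\bar M$ satisfying the Jacobi identity and both Leibniz rules. In particular $\ff$ acts on $\bar M$, and
\begin{equation}\label{eq:chain}
\{g,\mu\}=\sum_e\frac{\partial g}{\partial e}\{e,\mu\}\qquad(g\in O,\ \mu\in\bar M).
\end{equation}
Let $\pi\colon\bar M\to O$ take constant terms. For $\mu,\mu'\in\bar M$ we have
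\begin{equation}\label{eq:crossed}
\pi(\mu)\mu'=\pi(\mu')\mu,\qquad \{\pi(\mu),\mu'\}+\{\pi(\mu'),\mu\}=0 .
\end{equation}
We must show that $\pi$ is injective with image $\fp O$.

Let $\bar M_m$ be the $O$-span of the elements $\mathbf w\cdot r_i$ of level at most $m$. By \eqref{eq:chain}, the union of the $\bar M_m$ is stable under brackets. By the minimality of $M$, this union is $\bar M$. Sending $\mathbf w\epsilon_i$ to $\mathbf w\cdot r_i$ gives a surjection
$$\mathcal T_m\longrightarrow K\otimes_O(\bar M_m/\bar M_{m-1}).$$
Let $\xi,\eta$ be two of the monomials $\mathbf w\epsilon_i$, with degrees adding up to $m$, and let $\mu,\mu'$ be the corresponding elements of $\bar M$. By \eqref{eq:chain}, the image of $\phi(\xi)\eta$ is the class of $\{\pi(\mu),\mu'\}$. By \eqref{eq:crossed} and Lemma \ref{lem:peiffer}, the surjection therefore factors through $\fr_m$, and so its target is spanned by $\mathcal B_m$. Nakayama's lemma shows that $\mathcal B_m$ generates $\bar M_m/\bar M_{m-1}$.

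Thus $\mathcal B=\bigcup_m\mathcal B_m$ generates $\bar M$, and $\pi(\bar M)=\fp O$ by (P3). Any linear relation among the $\pi(b)$, $b\in\mathcal B$, holds in some $O_m$. There it is a combination of Koszul relations, since the sequence is regular. By \eqref{eq:crossed}, the Koszul relations already hold in $\bar M$. So $\pi$ is injective.
\end{proof}

Let $\Lambda$ be the $\hbar$-adic completion of $A/M$. By the proposition, $\hbar$ is a central regular element of $\Lambda$ and $\Lambda/\hbar\Lambda=K$. Hence every nonzero element of $\Lambda$ is $\hbar^j$ times a unit. We call the residue of that unit the \emph{leading coefficient} of the element. It follows that $\Lambda[1/\hbar]$ is a division ring. The field $K$ inherits the Poisson bracket.

\begin{lemma}\label{lem:lift}
Let $z\in A$ be pure of weight $d$. Suppose that its image in $\Lambda$ has valuation $j$ and leading coefficient in $K_m$. Then $z\equiv\hbar^jc\pmod M$ for a unit $c\in A$ which is pure of weight $d-j$ and has $c_0\in O_m$.
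\end{lemma}

\begin{proof}
Let $g\in O$ be pure with residue in $K_m$. Then $sg-s'\in\fp O$ for some $s,s'\in S_m$ with $s\notin\fp$. As $\fp$ is $\tau$-stable, we may replace $s$ by a homogeneous component outside $\fp$, and $s'$ by the matching component. If the residue of $g$ is zero we take $s'=0$. By (P3), $g-s'/s$ is a finite sum $\sum_{b\in\mathcal B} g_bb_0$ with $g_b\in O$. Clearing denominators and taking components again, we may assume that each $g_b$ is pure and that each term has the weight of $g$.

Apply this to $g=z_0$, and subtract from $z$ the element $\sum g_bb$ of $M$. If $j=0$ we are done. Otherwise the difference is divisible by $\hbar$, and we divide and use induction on $j$.
\end{proof}

The \emph{order} of $a\in K$ is the least $m$ with $a\in K_m$. Let $\Omega_m$ be the $K$-span of $dK_m$ in the space $\Omega_{K/k}$ of differentials. By \eqref{eq:prime}, the map $de\mapsto e$ identifies $\Omega_m/\Omega_{m-1}$ with $\fg_m$. If $g\in O_m$, then the class of $d\bar g$ is the image of $\sigma_m(g)$. If $a$ has order $m\geq1$, then $a$ is transcendental over $K_{m-1}$. So the class of $da$ in $\fg_m$, which we denote by $\sigma(a)$, is nonzero. We write $(u,v)=uvu^{-1}v^{-1}$.

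\begin{lemma}\label{lem:pair}
Suppose that no two linearly independent homogeneous elements of $\fg$ commute.
\begin{enumerate}[{\rm(a)}]
\item Let $a\in K\setminus k$, and let $b\in K$ be transcendental over $k(a)$. Then $\ord\{a,b\}>\ord a$. If $\ord b>\ord a$, then $\ord\{a,b\}=\ord a+\ord b$.
\item The centralizer of the two elements $x,y$ in $\Lambda$ is $k[[\hbar]]$.
\item Let $u,v$ be noncommuting units of $\Lambda$ with $\ord\bar v\le\ord\bar u$. Put $u_1=(u,v)$ and $u_2=(u,u_1)$. Then $u_1-1$ and $u_2-1$ are nonzero elements of $\hbar\Lambda$, and their leading coefficients have orders $0<m_1<m_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $m=\ord a$, and let $\mathcal L$ be the Lie derivative along $\{a,\cdot\}$, so that
$$\mathcal L(g\,dg')=\{a,g\}\,dg'+g\,d\{a,g'\}.$$
By \eqref{eq:symbol}, $\mathcal L$ maps $\Omega_l$ into $\Omega_{l+m}$ and induces $\ad\sigma(a)\colon\fg_l\to\fg_{l+m}$. Choose $g\in K$ so that the nonzero form $\eta=db-g\,da$ lies in $\Omega_l$ with $l\geq1$ minimal. The class of $\eta$ in $\fg_l$ is linearly independent of $\sigma(a)$. So $\mathcal L\eta=d\{a,b\}-\{a,g\}\,da$ has nonzero class in $\fg_{l+m}$, and $\ord\{a,b\}=l+m$. If $\ord b>m$, then $l=\ord b$.

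(b) Every $u\in\Lambda\setminus k[[\hbar]]$ can be written
\begin{equation}\label{eq:u}
u=\lambda+\hbar^iz,\qquad \lambda\in k[\hbar],\quad a:=\bar z\notin k .
\end{equation}
One of $\bar x,\bar y$ is transcendental over $k(a)$. By (a), the corresponding generator does not commute with $u$.

(c) Write $u$ as in \eqref{eq:u} and put $m=\ord a$. Then $\bar u\in K_m$, and hence $\bar v\in K_m$. Since $a$ is transcendental over $k$, the ring $\Lambda$ contains the field $k(z)$. Let $C$ be the centralizer of $z$, a closed subring of $\Lambda$.

Every $b\in K$ that is algebraic over $k(a)$ lifts to $C$. Indeed, let $p(X)=\sum p_lX^l$ be its minimal polynomial, with coefficients regarded in $k(z)$. For a lift $\beta$ of $b$, an element $\eta\in\Lambda$ and $n\geq1$, we have
$$p(\beta+\hbar^n\eta)\equiv p(\beta)+\hbar^np'(\beta)\eta\pmod{\hbar^{n+1}},$$
and $p'(\beta)$ is a unit. So exactly one lift $\beta$ satisfies $\sum p_l\beta^l=0$. As $z\beta z^{-1}$ is another such lift, $\beta\in C$.

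Since $v\notin C$, subtracting such lifts repeatedly leads to an expression $v=v'+\hbar^lv''$ with $v'\in C$ and with $b=\bar v''$ transcendental over $k(a)$. The leading coefficient of $u_1-1=(uv-vu)u^{-1}v^{-1}$ is then $c=\{a,b\}/(\bar u\bar v)$. By (a) it has order $m_1>m$. The leading coefficient of $u_2-1$ is $\{a,c\}/\bar u$, which has order $m+m_1$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Call a presentation \emph{good} if it has finitely many relators and the pair $(\fg,\fg)$, graded by degree, has finite depth over the countable field $K$. The presentation with $\fp=0$ and no relators is good: take $\fq=0$ and $H=\fg_1$ in Definition \ref{def:depth}.

A presentation \emph{extends} a finite one, with relators $r_1,\ldots,r_l$, if its relators and integers $n_i$ begin with the given ones and the two primes agree on $S_{n_l-1}$. For $l=0$ there is no condition.

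Each element of $M$ is obtained from the relators by finitely many sums, products and brackets with elements of $A$. These finitely many elements lie in one ring $S[1/f][[\hbar]]$ with $f\notin\fp$. A congruence modulo $M$ therefore remains valid in any presentation which has the relators involved and whose prime does not contain $f$. We call such an $f$ a \emph{denominator} for the congruence.

\begin{proposition}\label{prop:step}
Given a good presentation, let $u,v$ be pure units of $A$ which do not commute in $\Lambda$. Then there are distinct positive words $W,W'$, containing each letter equally often, and a good extension with one more relator, such that the following holds. In this extension and in every further extension, $u$ and $v$ are units and $W(u,v)\equiv W'(u,v)\pmod M$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:lie}(a), Lemma \ref{lem:pair} applies. We may assume that $\ord\bar v\le\ord\bar u$. Define $u_1,u_2\in A$ and $m_1<m_2$ as in Lemma \ref{lem:pair}(c). The $u_i$ are pure of weight $0$. By Lemma \ref{lem:lift},
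\begin{equation}\label{eq:tilde}
u_i\equiv\tilde u_i:=1+\hbar^{j_i}c_i\pmod M\qquad(i=1,2),
\end{equation}
where $j_i\geq1$, the element $\tilde u_i$ is pure of weight $0$, and $(c_i)_0\in O_{m_i}$ has residue of order $m_i$. Choose a denominator $f\notin\fp$ for \eqref{eq:tilde} such that $S[1/f][[\hbar]]$ also contains $u^{\pm1},v^{\pm1},c_1,c_2$.

Apply Theorem \ref{thm:lie}(b) to $\sigma(\bar c_1)$ and $\sigma(\bar c_2)$. We obtain an integer Lie polynomial $w$, of bidegree $(p,q)$ say, such that $\rho=w(\sigma(\bar c_1),\sigma(\bar c_2))$ is inert in $\fg$ and $(\fg/(\rho),\fg/(\rho))$ has finite depth. We take $p+q\geq2$, and we take $n=pm_1+qm_2$ so large that it exceeds all the $n_i$ and that $f\in S_{n-1}$.

In $w$, replace brackets by group commutators and integer linear combinations by products of powers. This gives a group word $\hat w$. For $i,i'\ge1$ and $z,z'\in A$ we have
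$$(1+\hbar^iz,\,1+\hbar^{i'}z')\equiv1+\hbar^{i+i'+1}\{z_0,z'_0\}\pmod{\hbar^{i+i'+2}}.$$
Hence, with $\nu=p(j_1+1)+q(j_2+1)-1$,
$$\hat w(\tilde u_1,\tilde u_2)\equiv1+\hbar^\nu w\bigl((c_1)_0,(c_2)_0\bigr)\pmod{\hbar^{\nu+1}},$$
where $w$ is evaluated with the Poisson bracket.

Let $\Gamma$ be the free group on $X,Y$, and let $\Sigma$ be the subsemigroup of $\Gamma/\gamma_{\nu+2}\Gamma$ generated by $X$ and $Y$. A nilpotent group has no free subsemigroup of rank two \cite{Mal}. So any two elements of $\Sigma$ have a common right multiple in $\Sigma$, and $\Sigma\Sigma^{-1}$ is the whole group. Thus there are positive words $W,W'$ and an element $h\in\gamma_{\nu+2}\Gamma$ with
$$W(W')^{-1}=\hat w\bigl((X,Y),(X,(X,Y))\bigr)\,h .$$
The right side lies in $[\Gamma,\Gamma]$, so each letter occurs equally often in $W$ and $W'$. Since $\gamma_{j+1}(A^*)\subseteq1+\hbar^jA$, we have $h(u,v)\in1+\hbar^{\nu+1}A$. Define
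$$r=\hbar^{-\nu}\bigl(\hat w(\tilde u_1,\tilde u_2)\,h(u,v)-1\bigr).$$
This is a pure element of $\mathcal A\cap S[1/f][[\hbar]]$, and by \eqref{eq:tilde}
\begin{equation}\label{eq:relation}
W(u,v)\,W'(u,v)^{-1}\equiv1+\hbar^\nu r\pmod M,
\end{equation}
with denominator $f$. By \eqref{eq:symbol}, the constant term $r_0=w((c_1)_0,(c_2)_0)$ lies in $O_{n-1}+O_{n-1}\ff_n$, and its symbol maps to $\rho\neq0$ in $\fg$. In particular $\bar r\neq0$, so $W\neq W'$.

We adjoin $r$ to the relators, with the integer $n$, and define a new prime $\fp'$. All the symbols have coefficients in $K_{n-1}$, and they form an inert sequence over that field. For $m<n$ keep $\mathcal B_m$ and $\fp\cap S_m$. For $m\geq n$ choose $\mathcal B'_m$ so that its symbols are a basis of the degree $m$ part of the enlarged ideal of relations, and define $\fp'\cap S_m$ inductively by \eqref{eq:prime}. The quotient ring in \eqref{eq:prime} is a polynomial ring over $K'_{m-1}$, so this gives a compatible sequence of primes. Conditions (P1)--(P3) hold.

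The new presentation is good. Indeed, $\fg$ and $\fg/(\rho)$ are infinite-dimensional by Theorem \ref{thm:lie}(a). So $K$ and the new residue field $K'$ are both purely transcendental of countably infinite degree over $K_{n-1}$. An isomorphism $K\cong K'$ over $K_{n-1}$ carries $\fg/(\rho)$ to the new Lie algebra.

Finally, in this extension and in every further one, $f$ is outside the prime and $r$ is a relator. So \eqref{eq:relation} gives the required congruence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
List the pairs of pure elements of $\mathcal A$ so that each pair occurs infinitely often. Start with the presentation having no relators. At step $s$, if the $s$th pair consists of units of the current ring $A$ which do not commute in the current $\Lambda$, apply Proposition \ref{prop:step}. Otherwise change nothing.

The integers $n_i$ increase, so for each $m$ the ideal $\fp\cap S_m$ and the set $\mathcal B_m$ are eventually constant. In the limit we obtain a presentation which extends all those constructed. From now on $\fp,A,M,\Lambda,\fg$ refer to it. A commuting pair of independent homogeneous elements of $\fg$ would involve only finitely many degrees and coefficients, and so would exist at a finite step. By Theorem \ref{thm:lie}(a) there is none, and Lemma \ref{lem:pair} applies.

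Let $D$ be the image in $\Lambda[1/\hbar]$ of the $\tau$-fixed subring of $A[1/\hbar]$. It is countable. By Lemma \ref{lem:lift}, each nonzero element of $D$ is represented by $\hbar^{-d}u$, where $u$ is a pure unit of $A$ of weight $d$. Its inverse $\hbar^du^{-1}$ also lies in $D$, so $D$ is a division ring. The $\hbar$-adic valuation on $D$ has associated graded ring contained in the commutative ring $K[\hbar^{\pm1}]$.

The ring $D$ contains $k$, $\hbar^{-1}x$ and $\hbar^{-1}y$. By Lemma \ref{lem:pair}(b), it is noncommutative and its centre lies in $k((\hbar))$. The automorphism $\tau$ acts continuously on $\Lambda[1/\hbar]$ and fixes $D$, so the centre is $k$.

It remains to find a relation between two given elements of $D$. We may assume that they do not commute. Write them as $\hbar^{-d}u$ and $\hbar^{-d'}v$, with $u,v$ pure units of $A$. By Lemma \ref{lem:lift}, $uv-vu\equiv\hbar^jc\pmod M$ for some unit $c$ of $A$. Choose a denominator $f\notin\fp$ for this congruence such that $u^{\pm1},v^{\pm1},c^{\pm1}\in S[1/f][[\hbar]]$. At every sufficiently late step, $f$ is outside the current prime and the finitely many relators involved are present. So at every such step $u$ and $v$ are units which do not commute in the current $\Lambda$.

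Proposition \ref{prop:step} was therefore applied to this pair at some step, and $W(u,v)=W'(u,v)$ in $\Lambda$ for distinct positive words $W,W'$. Since $\hbar$ is central and each letter occurs equally often in the two words, the elements $\hbar^{-d}u$ and $\hbar^{-d'}v$ satisfy the same relation.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary \ref{cor:centre}]
Chiba \cite{Chi} proved that the multiplicative group of a noncommutative division ring with uncountable centre has a free subgroup of rank two. So (3) implies (1). Clearly (1) implies (2), and (2) implies (3) by Theorem \ref{thm:main}.
\end{proof}

The subgroups of $D^*$ are far from solvable, although they have no free subsemigroups.

\begin{corollary}
Let $D$ be the division ring constructed above. Every solvable subgroup of $D^*$ is abelian. Moreover, there is a two-generator residually torsion-free nilpotent group which is not solvable and has no free subsemigroup of rank two.
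\end{corollary}

\begin{proof}
Let $G\le D^*$ be non-abelian. Take two noncommuting elements of $G$ and rescale them by powers of $\hbar$ to get units of $\Lambda$. This does not change group commutators. So Lemma \ref{lem:pair}(c) gives elements $u_1,u_2\in[G,G]\cap(1+\hbar\Lambda)$, and by Lemma \ref{lem:pair}(a) they do not commute. Thus $[G,G]$ is non-abelian, which proves the first assertion.

The group generated by $u_1$ and $u_2$ is therefore not solvable, and it has no free subsemigroup of rank two by Theorem \ref{thm:main}. It lies in $1+\hbar\Lambda$, where the subgroups $1+\hbar^j\Lambda$ form a central series with torsion-free factors and trivial intersection.
\end{proof}

\end{document}
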